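\documentclass[10pt,a4paper,fleqn]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs}
\usepackage{a4wide}
\usepackage{titlesec}
\titleformat{\section}{\large\bfseries}{\thesection}{1em}{}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sm}{\mathbb{S}^m}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}

\begin{center}
{\bf\large An isoperimetric inequality on rotationally symmetric manifolds\\ with a log-subharmonic density}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Let $M$ be a rotationally symmetric manifold of dimension $n\geq2$ with a radial density $f$ that weights both volume and perimeter. Suppose that $\log f$ is non-decreasing and subharmonic, and that the weighted area of a centred sphere is a non-decreasing function of its radius. We show that all centred balls are isoperimetric if and only if all centred spheres are stable. The data need only be locally Lipschitz, and we find all minimisers when the pole is regular. The result contains the log-convex density theorem, with its equality cases and without smoothness, in Euclidean space, hyperbolic space and the hemisphere. For $f\equiv1$ and an increasing warping function, it says that centred balls are isoperimetric exactly when the tangential curvature is non-increasing. We also show that subharmonicity cannot be dropped, so the generalised log-convex density conjecture is false in its unrestricted form.
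\end{abstract}

\section{Introduction}

Let $n\geq2$, $m:=n-1$ and $0<R\leq+\infty$. We equip $M:=(0,R)\times\Sm$ with the metric and density
\[
dr^2+\phi(r)^2g_{\Sm},\qquad f=e^{h(r)},
\]
where $\phi>0$ and $h$ are locally Lipschitz on $(0,R)$. Volume and perimeter weighted by $f$ are written $V$ and $P$. The centred ball $B_r$ is the set $(0,r)\times\Sm$, and a set is called bounded if it lies in $B_r$ for some $r<R$. Our subject is the problem
\begin{equation}\label{problem}
I(v):=\inf\big\{P(E):E\subset M\text{ has locally finite perimeter and }V(E)=v\big\},
\end{equation}
in which only bounded sets compete if $R<+\infty$. The problem in $\R^n$ with a radial perimeter density $p$ and a radial volume density $q$ is of this form: take the metric $(q/p)^2|dx|^2$ and $f=p^n/q^{m}$.

Put $A:=f\phi^m$. The sphere $\partial B_r$ has weighted area $|\Sm|A(r)$ and generalised mean curvature $H:=(\log A)'$. We consider three conditions:
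\begin{itemize}
\item[(A)] $A$ is non-decreasing and $A(0+)=0$;
\item[(B)] $\phi^mh'$ agrees a.e.\ with a non-negative non-decreasing function;
\item[(S)] $H'+m/\phi^2\geq0$ in the sense of distributions.
\end{itemize}
Condition (B) says that $\log f$ is non-decreasing and subharmonic. For smooth data, (S) says that every centred sphere is stable, that is, has non-negative second variation at fixed volume. Our first main result is that this local condition decides the global problem.

\begin{theorem}\label{main}
Assume (A) and (B). Then every centred ball is a minimiser for (\ref{problem}) if and only if (S) holds.
\end{theorem}

We call the pole \emph{regular} if $M$ can be identified with a punctured ball in $\R^n$, or with $\R^n\setminus\{0\}$, so that the densities $p$ and $q$ extend across the origin as positive locally Lipschitz functions. A smooth pole is regular. Our second main result gives the equality cases.

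\begin{theorem}\label{unique}
Assume (A), (B), (S) and that the pole is regular. A set $E$ is a minimiser for (\ref{problem}) if and only if, up to a null set, either it is a centred ball or there are radii $0\leq r_1<r_2<R$ such that
\begin{itemize}
\item[(i)] $f$ is constant on $B_{r_2}$;
\item[(ii)] $B_{r_2}\setminus B_{r_1}$ is radially isometric to the shell $\mathcal B_2\setminus\mathcal B_1$ between two concentric geodesic balls in a simply connected space form, where $\mathcal B_1=\emptyset$ if $r_1=0$;
\item[(iii)] $B_{r_1}\subset E\subset B_{r_2}$, and $E\setminus B_{r_1}$ corresponds to $\mathcal B\setminus\mathcal B_1$ for a geodesic ball $\mathcal B$ with $\mathcal B_1\subset\mathcal B\subset\mathcal B_2$.
\end{itemize}
\end{theorem}

We single out two special cases.

\begin{corollary}\label{spaceforms}
Let $M$ be Euclidean space, hyperbolic space or the open hemisphere, of any dimension $n\geq2$. Let $h:[0,R)\to\R$ be non-decreasing and convex. Then the minimisers for (\ref{problem}) are the centred balls and the geodesic balls contained in $\{f=f(0)\}$.
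\end{corollary}

\begin{corollary}\label{unweighted}
Let $f\equiv1$ and let $M$ be smooth with a smooth pole and $\phi'>0$. Then every centred ball is a minimiser for (\ref{problem}) if and only if the tangential sectional curvature $(1-\phi'^2)/\phi^2$ is non-increasing.
\end{corollary}

One might hope to remove (B). The generalised log-convex density conjecture, recorded in the introduction of \cite{DHKPZ} and credited there to Morgan, asserts that for smooth radial perimeter and volume densities on $\R^n$ centred balls are isoperimetric if they are stable. Our last result disproves this. It also shows that every failure of subharmonicity leads to a counterexample.

\begin{theorem}\label{sharp}
Let $\psi$ be a smooth radial non-decreasing function on $\R^n$ which is not subharmonic. For each small $\eps>0$ there is a smooth rotationally symmetric metric on $\R^n$ such that, with $f=e^{\eps\psi}$, conditions (A) and (S) hold but some centred ball is not a minimiser. For $\psi=-e^{-|x|^2}$ the metric is complete and every centred sphere is strictly stable.
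\end{theorem}

We do not claim that (B) is necessary for each individual manifold. The monotonicity in (A) cannot be omitted either. Take $f\equiv1$, $\phi=\sin r$ for $r\leq\pi-\delta$ and $\phi=\sin\delta$ thereafter. Then (B) and (S) hold, but for small $\delta$ a piece of the thin tube has less perimeter than the hemisphere of the same volume.

The Euclidean case of Corollary \ref{spaceforms} for smooth densities is Brakke's conjecture (\cite{RCBM} Conjecture 3.12). After partial results, including \cite{KZ} and \cite{FM}, it was proved by Chambers \cite{Chambers} together with uniqueness. McGillivray \cite{McG} removed the smoothness hypothesis for $n=2$ and went on to treat the hyperbolic plane \cite{McG2}. Silini \cite{Silini} proved that centred balls are isoperimetric in hyperbolic space for smooth strictly log-convex densities. For non-smooth $h$ the Euclidean inequality can be obtained from \cite{Chambers} by approximation, but its equality cases cannot. Howe \cite{Howe} studied warped products in which $A$ is log-convex, a stronger requirement than (S).

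For the power weights $p=|x|^k$, $q=|x|^l$ with $k\geq0$, the sharp stability range was conjectured to be the isoperimetric range in \cite{ABCMP}, where it is also shown that stable balls can fail to minimise when $k<0$. Fan, Li and Zhang \cite{FLZ} recently proved that conjecture for $n\geq3$; they credit the planar case to McGillivray. Their argument uses the dilation structure of these weights. If $k\geq0$ and $0<l+1-k\leq m/(k+m)$ then (A), (B) and (S) hold, so Theorem \ref{main} contains their inequality. We do not recover their uniqueness statement, as the pole is then singular in general.

In the unweighted case, surfaces of revolution with non-increasing Gauss curvature were treated in \cite{BC}, \cite{MHH} and \cite{Ritore}. In higher dimensions there are results under further curvature hypotheses by Bray and Morgan \cite{BM} and by Brendle \cite{Brendle}; see \cite{BX} for a weighted version of the latter. Guan, Li and Wang \cite{GLW} proved the inequality for radial graphs when $0\leq\phi'^2-\phi\phi''\leq1$. The necessity of the condition in Corollary \ref{unweighted} is known (\cite{LW}, \cite{Banerjee}). As far as we know, its sufficiency for arbitrary sets is new.

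The article is arranged as follows. In Section 2 we pass to conformal coordinates and reduce to the case in which (S) is an equality inside the ball under consideration. This is a radial comparison in the spirit of \cite{BM}. Sections 3 and 4 use spherical cap symmetrisation to describe a minimiser by a generating curve, as in \cite{Chambers} and \cite{McG}. Section 5 contains a monotonicity formula along this curve, which is where (B) enters in full. In Section 6 we bound the area of the minimiser from below in terms of its mean curvature. The idea of deducing an isoperimetric inequality from such a bound is taken from Kleiner \cite{Kleiner}. Section 7 contains the proofs of the results above.

\section{Some preliminaries}

{\em Conformal coordinates.} Define $t$ by $dt=dr/\phi$ and let $(t_-,t_+)$ be its range. Unless stated otherwise, radial functions are now functions of $t$, a prime denotes $d/dt$, and $B(\tau):=\{t<\tau\}$. Put
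\[
F:=f^{1/m},\qquad z:=\frac1{F\phi},\qquad \gamma:=\frac{F'}F,\qquad K:=-Fz',\qquad W:=\phi^{m-1}\gamma .
\]
Then $A=z^{-m}$ and $H=mK$. With respect to the product metric $dt^2+g_{\Sm}$, the perimeter density is $A$ and the volume density is $A\phi=z^{-n}/F$. Conditions (A), (B) and (S) give
\begin{equation}\label{hyp}
K\geq0,\qquad W\geq0\text{ is non-decreasing},\qquad \mu:=dK+Fz\,dt\geq0 .
\end{equation}
In particular $K$ and $W$ have locally bounded variation, and we choose them left-continuous. Define $J$ by $J(V(B(t)))=P(B(t))$. Its left derivative at $V(B(t))$ is $mK(t)$. As $A$ is non-decreasing, the divergence theorem for the field $A\,\partial_t$ gives
\begin{equation}\label{trunc}
P(E\cap B(t))\leq P(E)\quad\text{for bounded }E.
\end{equation}
The map $x=e^t\omega$, $\omega\in\Sm$, places $M$ in $\R^n$ with $p=(e^tz)^{-m}$ and $q=(e^tz)^{-n}/F$. So the pole is regular if and only if $t_-=-\infty$ and both $\gamma$ and $z'/z+1$ are $O(e^t)$ as $t\to-\infty$.

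\begin{lemma}\label{classical}
Assume (\ref{hyp}) and $t_-=-\infty$. Suppose that $\gamma=0$ and $\mu=0$ on $(-\infty,T)$. Then $B(T)$ is a geodesic ball in a space form with constant density, and $A$ is strictly increasing on $(-\infty,T)$. Each $E\subset B(T)$ of positive volume satisfies $P(E)\geq J(V(E))$, with equality only if $E$ is equivalent to a geodesic ball.
\end{lemma}

{\em Proof.} Here $F$ is constant and $z''=z$. Since $z>0\geq z'$, we have $z=c_1e^{-t}+c_2e^t$ with $c_1>0$, and $z'<0$. The metric $F^{-2}(c_1+c_2|x|^2)^{-2}|dx|^2$ has constant curvature. The last assertion is the classical isoperimetric theorem in space forms (see \cite{RitoreBook}). \qed

{\em A comparison of densities.} The next lemma removes $\mu$ from a given centred ball.

\begin{lemma}\label{reduction}
Assume (\ref{hyp}) and let $t_-<t_0<\tau<t_+$. Put $F_0:=F$ on $[t_0,t_+)$ and $F_0:=F(t_0)$ on $(-\infty,t_0]$. If the pole is regular we also allow $t_0=-\infty$ and $F_0=F$. Put $z_0:=z$ on $[\tau,t_+)$, and on $(-\infty,\tau]$ let $z_0$ solve
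\[
(F_0z_0')'=F_0z_0,\qquad z_0(\tau)=z(\tau),\qquad -F_0z_0'(\tau-)=K(\tau).
\]
Then, with the obvious notation,
\begin{itemize}
\item[(i)] $z/z_0$ is non-decreasing and at most $1$ on $(t_0,t_+)$;
\item[(ii)] the pair $(z_0,F_0)$ satisfies (\ref{hyp}), has a regular pole, and $\mu_0=0$ on $(-\infty,\tau)$.
\end{itemize}
\end{lemma}

{\em Proof.} The equation gives $z_0>0$ and $K_0>0$ on $(-\infty,\tau)$. On $(t_0,\tau]$ the Wronskian $K_0z-Kz_0=Fz_0^2(z/z_0)'$ has differential $-z_0\,d\mu\leq0$ and vanishes at $\tau$. So it is non-negative, which proves {\em (i)}. Next, $W_0=(z/z_0)^{m-1}W$ above $t_0$ and $W_0=0$ below $t_0$, so $W_0$ is non-decreasing. Also $\mu_0=\mu$ on $[\tau,t_+)$. Finally $a_0:=-z_0'/z_0\geq0$ satisfies
\[
(a_0-1)'=(a_0+1-\gamma_0)(a_0-1)-\gamma_0
\]
below $\tau$, where $\gamma_0=O(e^t)$. Integrating backwards in $t$ shows first that $a_0\to1$. The coefficient $a_0+1-\gamma_0$ is then eventually at least $3/2$, and a second integration gives $a_0-1=O(e^t)$. \qed

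\section{Existence, regularity and spherical cap symmetry}

Throughout Sections 3--6 we assume (\ref{hyp}), that the pole is regular, and that $\mu=0$ on $(-\infty,\tau)$. We regard $M$ as a subset of $\R^n$. Fix $T_0\in(\tau,t_+)$ and consider the functional
\[
\mathscr G(E):=P(E)-J\big(\min\{V(E),V(B(\tau))\}\big),\qquad E\subset B(T_0).
\]
It has a minimiser by compactness and lower semi-continuity, and $\min\mathscr G\leq\mathscr G(\emptyset)=0$.

Let $\theta\in[0,\pi]$ be the angle between $x$ and $e_1$. The spherical cap symmetral of $E$ is obtained by replacing the section of $E$ on each centred sphere by a cap about $e_1$ of the same measure.

\begin{lemma}\label{regularity}
Let $E$ minimise $\mathscr G$ and have positive volume. Then its spherical cap symmetral also minimises $\mathscr G$ and is equivalent to an open set with $C^1$ boundary.
\end{lemma}

{\em Proof.} Symmetrisation does not increase the Euclidean perimeter in any radial Borel set (\cite{CPS} Theorem 1.1). So it does not increase $P$, and it preserves $V$. We may therefore assume that $E$ is symmetric.

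Let $E'$ differ from $E$ inside a Euclidean ball $U$ of small radius $\varrho$. Comparing $E$ with $E'\cap B(T_0)$ and using (\ref{trunc}), we get $P(E)\leq P(E')+C\varrho^n$. As $p$ is positive and Lipschitz, it follows as in \cite{McG} Section 3 that $|D\chi_E|(U)\leq|D\chi_{E'}|(U)+C\varrho^n$. We use the regularity theory for such almost minimal sets (\cite{Tamanini}; see also \cite{Maggi} Part III). It states that the boundary is $C^1$ outside a closed singular set of dimension at most $n-8$, that blow-ups are minimising cones, and that a point is regular if a blow-up there is a half-space.

A singular point off the axis would generate an orbit of singular points of dimension $n-2$, which is impossible. A blow-up at a point of the axis is an axially symmetric minimising cone, and is regular off the axis for the same reason. A circular cone is minimal only if it is a hyperplane, so the blow-up is a half-space. \qed

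From now on $E$ is such a symmetric open minimiser, and \emph{we assume that $E$ is not a centred ball}. Define $T$ and $t_*$ by
\[
T:=\sup_Et,\qquad V(B(t_*))=\min\{V(E),V(B(\tau))\},
\]
and put $z_*:=z(t_*)$. Then
\begin{equation}\label{standing}
t_*<T,\qquad \mu=0\text{ on }(-\infty,t_*),\qquad P(E)\leq P(B(t_*)).
\end{equation}

{\em The generating curve.} The point $(t,\theta)=(T,0)$ lies on $\partial E$. Follow $\partial E$ from this point in a meridian half-plane until it returns to the axis. Let $s\geq0$ be arc-length for $dt^2+d\theta^2$, and denote $d/ds$ by a dot. Write the outer normal as $\cos\sigma\,\partial_t+\sin\sigma\,\partial_\theta$. Cap symmetry gives $\sigma\in[0,\pi]$, and
\[
\dot t=-\sin\sigma,\qquad \dot\theta=\cos\sigma,\qquad \sigma(0)=0 .
\]
The parameter interval is infinite if the curve ends at the origin. Put
\[
\Phi(\beta):=\int_0^\beta\sin^{m-1}x\,dx,\qquad
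\mathscr A(s):=\int_0^s(z_*/z)^m\sin^{m-1}\theta\,ds .
\]
The portion of $\partial E$ generated by $[0,s]$ has weighted area $P(B(t_*))\mathscr A(s)/\Phi(\pi)$. Hence
\begin{equation}\label{upper}
\mathscr A(s)\leq\Phi(\pi)\quad\text{for all }s.
\end{equation}
On the other hand $z\leq z_*$ for $t\geq t_*$, so
\begin{equation}\label{trivial}
\mathscr A(s)\geq\Phi(\theta(s))\quad\text{whenever }t(s)\geq t_*,
\end{equation}
and this is strict unless $\sigma\equiv0$ on $[0,s]$.

If $\sigma$ vanished identically, $\partial E$ would contain $\partial B(T)$, and (\ref{standing}) would force $E=B(T)$. So $\sigma$ takes small positive values at points where $t$ is arbitrarily close to $T$. We may thus fix a maximal open interval $\mathcal I=(s_0,s_\infty)$ on which $0<\sigma<\pi$, such that
\[
\sigma(s_0)=0,\qquad t(s_0)>t_* .
\]
On $\mathcal I$ the function $t$ is strictly decreasing, and we view radial functions as functions of $s$. Note that $K$ is right-continuous in $s$.

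\section{Generalised mean curvature}

\begin{lemma}\label{EL}
There is a constant $\Lambda$ with $0<\Lambda\leq K(t_*)$ and the following property. Put
\[
u:=\cos\sigma,\qquad a:=K\phi,\qquad \ell:=\Lambda\phi,\qquad k:=\cot\theta\sin\sigma,\qquad D:=\ell-au-k .
\]
Then $\sigma$ is locally Lipschitz on $\mathcal I$, and a.e.\ on $\mathcal I$
\begin{gather}
\dot\sigma=k+mD=\ell-au+(m-1)D,\label{ode}\\
\frac d{ds}\big(A\sin^{m-1}\theta\sin\sigma\big)=m(\ell u-a)A\sin^{m-1}\theta .\label{flux}
\end{gather}
\end{lemma}

{\em Proof.} Over $\mathcal I$ the curve is a $C^1$ graph $\theta=\theta(t)$. Up to a common factor, its contributions to perimeter and volume are
\[
\int A\sin^{m-1}\theta\sqrt{1+\theta'^2}\,dt\qquad\text{and}\qquad\int A\phi\,\Phi(\theta)\,dt .
\]
Compactly supported variations of $\theta(t)$ keep $E$ inside $B(T_0)$, and $E$ minimises perimeter at fixed volume. So there is a Lagrange multiplier $m\Lambda$ for which
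\[
(Au\sin^{m-1}\theta)'+(m-1)A\sin^{m-2}\theta\cos\theta/\sin\sigma=m\Lambda A\phi\sin^{m-1}\theta
\]
weakly. Thus $u$ is locally Lipschitz. Since $A'=maA$, $\theta'=-\cot\sigma$ and $u'=\dot\sigma$, this equation is (\ref{ode}), and (\ref{flux}) follows by differentiation.

Apply the minimality of $\mathscr G$ to a variation which decreases the volume. It shows that $m\Lambda$ is at most the left derivative of $v\mapsto J(\min\{v,V(B(\tau))\})$ at $V(E)$. This derivative is $mK(t_*)$ or $0$. Finally, the function differentiated in (\ref{flux}) vanishes at $s_0$ and is positive on $\mathcal I$. Therefore $\ell u>a\geq0$ at points arbitrarily close to $s_0$, and $\Lambda>0$. \qed

By (\ref{ode}), $mD$ is the difference between the principal curvatures $\dot\sigma$ and $k$ in the product metric. We will follow it through the quantity
\[
N:=\phi^{m-1}D\sin^m\theta=\phi^{m-1}\big\{(\ell-au)\sin^m\theta-\sin^{m-1}\theta\cos\theta\sin\sigma\big\}.
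\]

\begin{lemma}\label{ends}
As $s\uparrow s_\infty$ one of the following occurs:
\begin{itemize}
\item[(a)] $\sigma\to0$ and $t$ stays bounded;
\item[(b)] $\sigma\to\pi$, $\theta\to0$ and $t$ stays bounded;
\item[(c)] $t\to-\infty$ and $\theta,\sigma\to\pi/2$.
\end{itemize}
Moreover $N(s_0+)\geq0$ and $N(s_\infty-)\leq0$.
\end{lemma}

{\em Proof.} If the arc ends at the origin then (c) holds, because $\partial E$ is $C^1$ and axially symmetric. Otherwise $\sigma(s_\infty)\in\{0,\pi\}$. Suppose that $\sigma(s_\infty)=\pi$. Then $\theta$ is decreasing near $s_\infty$, so $\theta(s_\infty)<\pi$.

Assume for a contradiction that $\theta(s_\infty)>0$. Near this point $E=\{t>g(\theta)\}$ with $g\in C^1$, where $g_\theta\geq0$ and $g_\theta$ vanishes at $\theta(s_\infty)$. Replace $g$ by $g-\eps\xi$ with a test function $\xi\geq0$, and restore the volume by a variation supported over $\mathcal I$. As $A$ is non-decreasing, minimality gives
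\[
-\int A(g)\sin^{m-1}\theta\,\frac{g_\theta}{\sqrt{1+g_\theta^2}}\,\xi_\theta\,d\theta\geq m\Lambda\int(A\phi)(g)\sin^{m-1}\theta\,\xi\,d\theta .
\]
So the coefficient of $\xi_\theta$ in the first integrand is strictly increasing. But it is non-negative and vanishes at an interior point. This contradiction proves (b).

In case (b), $N\to0$. In case (c), $\phi\to0$ and $a$ is bounded, so again $N\to0$. At $s_0$, and at $s_\infty$ in case (a), $N$ has the one-sided limit $\phi^{m-1}(\ell-a)\sin^m\theta$. The positive function in (\ref{flux}) tends to zero at these ends. Hence the limit of $\ell-a$ is non-negative at $s_0$ and non-positive at $s_\infty$. \qed

\section{A monotonicity formula}

Let $\tilde\mu\geq0$ be the measure $\mu$ transported to $\mathcal I$ by $t\mapsto s$. Put $X:=\sin\sigma/\sin\theta$.

\begin{lemma}\label{identities}
On $\mathcal I$ we have $\dot X=muD/\sin\theta$ a.e.\ and, as measures,
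\begin{equation}\label{dN}
dN=W\sin^m\theta\sin\sigma\,\dot\sigma\,ds+u\,\phi^m\sin^m\theta\,d\tilde\mu .
\end{equation}
\end{lemma}

{\em Proof.} The definitions give
\begin{equation}\label{radial}
\dot z=az\sin\sigma,\qquad\dot\phi=-(a-\gamma)\phi\sin\sigma,\qquad dK=\phi^{-1}\sin\sigma\,ds-d\tilde\mu .
\end{equation}
From (\ref{ode}) we obtain the formula for $\dot X$, and also $\dot k=-u\sin\sigma+mDu\cot\theta$. Since $k+D=\phi(\Lambda-Ku)$,
\[
d(k+D)=\big\{-(a-\gamma)(k+D)-u+a(k+mD)\big\}\sin\sigma\,ds+u\phi\,d\tilde\mu .
\]
Subtracting $\dot k\,ds$,
\[
dD=\big\{[(m-1)aD+\gamma(k+D)]\sin\sigma-mDu\cot\theta\big\}\,ds+u\phi\,d\tilde\mu .
\]
The factor $\phi^{m-1}\sin^m\theta$ has logarithmic derivative $-(m-1)(a-\gamma)\sin\sigma+mu\cot\theta$. The product rule now gives (\ref{dN}). \qed

Let $s_1\in(s_0,s_\infty]$ be maximal such that $u>0$ on $(s_0,s_1)$.

\begin{proposition}\label{outer}
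We have $D\geq0$ on $(s_0,s_1)$. Moreover, if $N(s_1-)\leq0$ then
\begin{itemize}
\item[(i)] $D=0$, $\tilde\mu=0$ and $X$ is constant on $(s_0,s_1)$;
\item[(ii)] $s_0=0$, and $\gamma=0$ for $t<T$.
\end{itemize}
\end{proposition}

{\em Proof.} Put $\Upsilon(\sigma):=\int_0^\sigma\sin^{m+1}x\,dx$ and
\[
Y:=N-WX^{-m}\Upsilon(\sigma)\leq N .
\]
The first term on the right of (\ref{dN}) is $WX^{-m}\,d\Upsilon$. So by Lemma \ref{identities},
\begin{equation}\label{dY}
dY=-X^{-m}\Upsilon\,dW+\kappa N\,ds+u\,\phi^m\sin^m\theta\,d\tilde\mu,\qquad
\kappa:=\frac{m^2\gamma u\Upsilon}{\sin^{m+1}\sigma}.
\end{equation}
On $(s_0,s_1)$ the first and third terms are non-negative, because $W$ is non-increasing in $s$ and $u>0$. Also $\Upsilon\leq\sigma\sin^{m+1}\sigma$ there. Thus $\kappa\geq0$ is bounded near $s_0$, and $Y(s_0+)=N(s_0+)\geq0$. From $dY\geq\kappa Y\,ds$ we deduce that $Y$ is non-negative and non-decreasing. In particular $D\geq0$.

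If $N(s_1-)\leq0$ then $Y\equiv0$ on $(s_0,s_1)$. By (\ref{dY}), $\tilde\mu=0$ and $\gamma N=0$ a.e.\ there. As $N=WX^{-m}\Upsilon$, it follows that $W=0$ and $N=0$. Hence $X$ is a positive constant. Then $\sigma(s_0)=0$ forces $\sin\theta(s_0)=0$, so $s_0=0$. Finally $W$ vanishes just below $T$, and so for all $t<T$ by (\ref{hyp}). \qed

At a zero of $u$ the function $D$ is continuous, so $\sigma$ is differentiable there with $\dot\sigma=\ell+(m-1)D$. If $s_1<s_\infty$ then $D(s_1)\geq0$ and $\dot\sigma>0$ near $s_1$. In this case let $s_2\in(s_1,s_\infty]$ be maximal such that $u<0$ on $(s_1,s_2)$.

\begin{lemma}\label{inner}
Suppose that $s_1<s_\infty$. Then
\begin{itemize}
\item[(i)] $D(s_2)<0$ if $s_2<s_\infty$;
\item[(ii)] $D\leq0$ at each point of $[s_1,s_2)$ where $t\leq t_*$;
\item[(iii)] $\min\{D,0\}=o(|u|)$ as $s\downarrow s_1$.
\end{itemize}
\end{lemma}

{\em Proof.} {\em (i)} This holds because $\dot\sigma(s_2)\leq0$.

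{\em (ii)} Suppose that $N>0$ at such a point. The measure $\tilde\mu$ vanishes beyond it. As long as $N>0$ and $u\leq0$, we have $\dot\sigma>0$ by (\ref{ode}), and $N$ is non-decreasing by (\ref{dN}). So both conditions persist up to $s_\infty$ and $N(s_\infty-)>0$. This contradicts Lemma \ref{ends}.

{\em (iii)} Near $s_1$ we have $\dot\sigma>0$ and $|u|$ is increasing. So (\ref{dN}) gives $N(s)\geq-C|u(s)|\,\tilde\mu((s_1,s])$, and the last factor tends to zero. \qed

\section{A comparison theorem for area}

Put
\[
L:=\ell^2-a^2,\qquad Q:=z^2(1+L)=z^2+\frac{\Lambda^2-K^2}{F^2}.
\]
In a space form with constant density, $Q$ is a constant. Up to the factor $F^2$, it is the intrinsic curvature of the spheres with mean curvature $m\Lambda$. Define
\[
Z:=\begin{cases}z\sqrt{1+L^+}&\text{for }t\geq t_*,\\ z_*&\text{for }t\leq t_*,\end{cases}
\qquad y:=Z/z,
\]
where $L^+:=\max\{L,0\}$. The two definitions agree at $t_*$ because $\Lambda\leq K(t_*)$.

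\begin{lemma}\label{Z}
The function $Z$ is non-increasing in $t$, $Z\leq z_*$, and $y^2\geq1+L$.
\end{lemma}

{\em Proof.} As measures in $t$,
\begin{equation}\label{dQ}
dQ=-\frac{K(t)+K(t+)}{F^2}\,d\mu-2\gamma(Q-z^2)\,dt .
\end{equation}
So $Q$ has non-positive singular part, and $Q'\leq0$ a.e.\ on $\{Q\geq z^2\}$. As $z$ is non-increasing, so is $\max\{Q,z^2\}$, and this equals $Z^2$ for $t\geq t_*$. For $t<t_*$ we have $\mu=0$, whence $K\geq K(t_*)\geq\Lambda$ and $Q\leq z^2$. By (\ref{dQ}), $Q$ is non-decreasing there, and so $Q\leq Q(t_*)\leq z_*^2$. \qed

Define a smooth increasing bijection $\Psi:\R\to(0,\Phi(\pi))$ by
\[
\Psi\big(-\cos\beta/\sin^m\beta\big)=\Phi(\beta),\qquad0<\beta<\pi .
\]

\begin{lemma}\label{Psi}
If $\rho>0$ and $\rho^2+c^2\geq1$ then
$\displaystyle\Psi'(-c/\rho^m)\leq\frac{\rho^{2m}}{1+(m-1)c^2}$.
\end{lemma}

{\em Proof.} Write $\zeta=-c/\rho^m=-\cos\beta/\sin^m\beta$. Differentiation gives $1/\Psi'(\zeta)=\sin^{-2m}\beta+(m-1)\zeta^2$. We have $\sin\beta\leq\rho$, for otherwise $|\cos\beta|\geq|c|$ and $1>\rho^2+c^2$. The claim follows. \qed

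For the next two propositions we assume that
\begin{equation}\label{turning}
s_1<s_\infty\quad\text{and}\quad t(s_1)\geq t_* .
\end{equation}
At points of $(s_0,s_2)$ with $\theta<\pi/2$ we define $c$ and $\rho$ as follows. If $D\geq0$ and $t\geq t_*$, put
\begin{equation}\label{plus}
\epsilon:=\frac k{\ell-au}\in(0,1],\qquad c:=\cos\theta\,\frac{\ell u-a}{\ell-au},\qquad\rho:=\sin\theta\sqrt{1+\epsilon^2L^+}.
\end{equation}
If $D\leq0$ and $u<0$, put
\begin{equation}\label{minus}
c:=\frac{\cos\theta-\ell\sin\theta\sin\sigma}u,\qquad\rho:=y\sin\theta .
\end{equation}
By Proposition \ref{outer} and Lemma \ref{inner}, at least one case applies. When $D=0$ both give $c=u\cos\theta-a\sin\theta\sin\sigma$ and $\rho=y\sin\theta$. Set
\[
\Xi:=\Psi(-c/\rho^m).
\]
To explain these definitions, consider a round sphere with $\Lambda=K(t_*)$ in a space form. There $(c,\rho)=(\cos\beta,\sin\beta)$, where $\beta$ is the intrinsic polar angle, and $\Xi=\mathscr A$. In general we first alter the data so as to make $D$ vanish. In (\ref{plus}) we multiply $(\ell,a)$ by $\epsilon$, and in (\ref{minus}) we increase $a$.

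\begin{proposition}\label{derivative}
Assume (\ref{turning}). Where $\Xi$ is defined we have $\rho^2+c^2\geq1$, and $c<0$ if $u<0$. Moreover
\[
\dot\Xi\leq y^m\sin^{m-1}\theta\quad\text{a.e.,}
\]
with strict inequality a.e.\ on $\{D\neq0\}$.
\end{proposition}

{\em Proof.} Each formula below defines a function of locally bounded variation. Two such functions have the same derivative a.e.\ on the set where they agree, so we may treat the cases separately.

{\em The case (\ref{plus}).} Put $e:=a/\ell=K/\Lambda$ and $w:=(u-e)/(1-eu)$, so that $c=w\cos\theta$ and $1-eu>0$. Then
\begin{equation}\label{w}
1\mp w=\frac{(1\mp u)(\ell\pm a)}{\ell-au},\qquad1-c^2=(1+\epsilon^2L)\sin^2\theta .
\end{equation}
By (\ref{radial}), $\dot e\leq\sin\sigma/\ell$. Hence
\[
-\dot c\leq uw\sin\theta+\cos\theta\sin\sigma\,\frac{(1-e^2)\dot\sigma+\sin^2\sigma/\ell}{(1-eu)^2}.
\]
Substitute $\cos\theta\sin\sigma=\epsilon\ell(1-eu)\sin\theta$ and $\dot\sigma=\ell(1-eu)(m-(m-1)\epsilon)$, and use the identity $uw+\sin^2\sigma/(1-eu)=1$. This gives
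\begin{equation}\label{cplus}
-\frac{\dot c}{\sin\theta}\leq1+\epsilon(m-(m-1)\epsilon)L-\frac{(1-\epsilon)\sin^2\sigma}{1-eu}.
\end{equation}
The last term is strictly negative if $D>0$, which accounts for strictness.

Suppose that $L\geq0$. Then $\rho^2+c^2=1$ and $\Xi=\Phi(\arccos c)$. So $\dot\Xi=-\rho^{m-2}\dot c\leq G(\epsilon)\sin^{m-1}\theta$, where
\[
G(\epsilon):=(1+\epsilon^2L)^{(m-2)/2}\big\{1+\epsilon(m-(m-1)\epsilon)L\big\}.
\]
For fixed $L$,
\[
\frac{dG}{d\epsilon}=mL(1-\epsilon)\big(1+(m-1)\epsilon^2L\big)(1+\epsilon^2L)^{(m-4)/2}\geq0 .
\]
Therefore $G(\epsilon)\leq G(1)=y^m$.

Suppose that $L\leq0$. Then $y=1$ and $\rho=\sin\theta$. By (\ref{w}), $w\leq-1$, so $c\leq-\cos\theta$ and $\rho^2+c^2\geq1$. As $\epsilon(m-(m-1)\epsilon)\geq\epsilon^2$, (\ref{w}) and (\ref{cplus}) give $-\dot c\sin\theta\leq1-c^2$. Also $c\,\dot\rho=cu\cos\theta\leq c^2$. Consequently
\begin{equation}\label{zeta}
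\frac d{ds}\Big(-\frac c{\rho^m}\Big)=\frac1{\rho^m}\Big(-\dot c+mc\frac{\dot\rho}\rho\Big)\leq\frac{1+(m-1)c^2}{\rho^m\sin\theta}.
\end{equation}
By Lemma \ref{Psi}, $\dot\Xi\leq\rho^m/\sin\theta=y^m\sin^{m-1}\theta$.

{\em The case (\ref{minus}).} Put $\delta:=D/u\geq0$ and $b:=a+\delta$. Then $k=\ell-bu$, and
\begin{equation}\label{cminus}
\frac c{\sin\theta}=u\cot\theta-b\sin\sigma=\frac{\ell u-b}{\sin\sigma}<0,\qquad1-c^2=(1+\ell^2-b^2)\sin^2\theta .
\end{equation}
Since $b\geq a\geq0$, Lemma \ref{Z} gives $\rho^2+c^2\geq1$. Differentiate $uc=\cos\theta-\ell\sin\theta\sin\sigma$ using (\ref{radial}) and (\ref{cminus}) to get
\[
\frac{u\dot c}{\sin\theta}=-u+(a-\gamma)\ell\sin^2\sigma-\ell uk-b\dot\sigma .
\]
Now $\dot\sigma=k+mu\delta$ and $(\ell u+b)k=u(\ell^2-b^2)+b\ell\sin^2\sigma$. It follows that
\[
-\frac{\dot c}{\sin\theta}=1+\ell^2-b^2+mb\delta+\frac{(\delta+\gamma)\ell\sin^2\sigma}u\leq\frac{1-c^2}{\sin^2\theta}+mb\delta,
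\]
with strict inequality if $D<0$. As $Z$ is non-decreasing in $s$,
\[
\frac{\dot\rho}\rho\geq u\cot\theta-a\sin\sigma=\frac c{\sin\theta}+\delta\sin\sigma .
\]
Multiplying by $c<0$ and using (\ref{cminus}),
\[
c\,\frac{\dot\rho}\rho\leq\frac{c^2}{\sin\theta}+\delta(\ell u-b)\sin\theta\leq\frac{c^2}{\sin\theta}-b\delta\sin\theta .
\]
The terms in $b\delta$ cancel and we obtain (\ref{zeta}) again. Lemma \ref{Psi} completes the proof. \qed

\begin{proposition}\label{area}
Assume (\ref{turning}). Then $\mathscr A(s_2)\geq\Phi(\pi)$. If equality holds then $D=0$ and $Z=z_*$ a.e.\ on $(s_0,s_2)$.
\end{proposition}

{\em Proof.} {\em The starting point.} Note that $\theta$ increases on $(s_0,s_1)$ and decreases on $(s_1,s_2)$. We find $s_\circ$ such that $\Xi$ is defined on $(s_\circ,s_2)$ and
\begin{equation}\label{start}
\liminf_{s\downarrow s_\circ}\Xi(s)\leq\mathscr A(s_\circ).
\end{equation}
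If $\theta(s_1)<\pi/2$, take $s_\circ:=s_0$. There is a sequence $s\downarrow s_0$ along which $\sigma^2/(\ell-au)\to0$. For otherwise $\dot\sigma\leq m(\ell-au)\leq C\sigma^2$ near $s_0$, which is incompatible with $\sigma(s_0)=0$ and $\sigma>0$. Along this sequence $w\to1$ by (\ref{w}), so $L>0$ and $\Xi\to\Phi(\theta(s_0))$. Now (\ref{start}) follows from (\ref{trivial}).

Suppose instead that $\theta(s_1)\geq\pi/2$. Where $u\leq0$ and $\theta\geq\pi/2$ we have $D\geq\ell>0$. By Lemmas \ref{ends} and \ref{inner}, there is then a point $s_\circ\in[s_1,s_2)$ with $\theta(s_\circ)=\pi/2$ and $t(s_\circ)>t_*$. Formula (\ref{plus}) applies just beyond $s_\circ$ and gives $\Xi(s_\circ+)=\Phi(\pi/2)$. By (\ref{trivial}), (\ref{start}) holds with strict inequality.

{\em The end point.} We claim that $\Xi(s_2-)=\Phi(\pi)$. If $s_2<s_\infty$ then $D(s_2)<0$, so the numerator of $c$ in (\ref{minus}) has a positive limit. Thus $c\to-\infty$ while $\rho$ stays bounded. If $s_2=s_\infty$ then (b) or (c) of Lemma \ref{ends} occurs. In both cases $\rho\leq z_*\sin\theta/z\to0$, while $c<0$ and $\rho^2+c^2\geq1$. So $-c/\rho^m\to+\infty$ in every case.

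{\em Integration.} We check that $\Xi$ has no increasing singular part. For $t\geq t_*$, regard $\Xi$ as a function of $(t,\theta,\sigma,K)$. It is locally Lipschitz on $\{\ell-au>0\}$ when given by (\ref{plus}) alone, and on $\{u<0\}$ when given by (\ref{plus}) or (\ref{minus}) according to the sign of $D$. It is also non-decreasing in $K\geq0$. Indeed, in (\ref{plus}) the function $c$ is decreasing in $K$, and $\Xi$ equals $\Phi(\arccos c)$ or $\Psi(-c/\sin^m\theta)$. In (\ref{minus}), $c<0$ is independent of $K$ and $\rho$ is non-increasing in $K$.

By (\ref{radial}), $K-Cs$ is locally non-increasing for suitable $C$. So the same holds for $\Xi$ on the parts of $(s_\circ,s_1]$ and $(s_1,s_2)$ where $t\geq t_*$. On the part of $(s_1,s_2)$ where $t\leq t_*$, $\Xi$ is given by (\ref{minus}) with $y=z_*/z$ and is locally Lipschitz.

It remains to see that $\Xi$ is right-continuous at $s_1$ when $s_\circ<s_1$. This is clear if $D(s_1)>0$. Suppose that $D(s_1)=0$. As $s\downarrow s_1$ we have $\epsilon\to1$ in (\ref{plus}), and $\delta\to0$ in (\ref{minus}) by Lemma \ref{inner}. So $(c,\rho)$ tends to its value $(-a\sin\theta,y\sin\theta)$ at $s_1$.

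The increment of $\Xi$ is therefore at most the integral of its a.e.\ derivative. By Proposition \ref{derivative} and Lemma \ref{Z},
\[
\Phi(\pi)\leq\mathscr A(s_\circ)+\int_{s_\circ}^{s_2}\dot\Xi\,ds
\leq\mathscr A(s_\circ)+\int_{s_\circ}^{s_2}(Z/z)^m\sin^{m-1}\theta\,ds\leq\mathscr A(s_2).
\]
Equality requires $\theta(s_1)<\pi/2$, so that $s_\circ=s_0$. It also requires $D=0$ and $Z=z_*$ a.e. \qed

\begin{theorem}\label{key}
Assume (\ref{hyp}), that the pole is regular, and that $\mu=0$ on $(-\infty,\tau)$. Then
\begin{itemize}
\item[(i)] if a minimiser of $\mathscr G$ has positive volume and is not equivalent to a centred ball, then $\gamma=0$ and $\mu=0$ on $(-\infty,T)$, where $T$ is the essential supremum of $t$ on it;
\item[(ii)] $P(E)\geq P(B(\tau))$ for every bounded set $E$ with $V(E)\geq V(B(\tau))$.
\end{itemize}
\end{theorem}

{\em Proof.} {\em (i)} Symmetrisation does not change $T$, and it produces a centred ball only from a centred ball. So we are in the situation studied above. There are three cases.

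Suppose that $t(s_1-)<t_*$. Then $N(s_1-)\leq0$, by Lemma \ref{ends} if $s_1=s_\infty$ and by Lemma \ref{inner} otherwise. Proposition \ref{outer} gives $\gamma=0$ on $(-\infty,T)$ and $\mu=0$ on $(t(s_1-),T)$. Together with (\ref{standing}) this is the claim.

Suppose that $t(s_1-)\geq t_*$ and $s_1=s_\infty$. Then $X$ is a positive constant by Lemma \ref{ends} and Proposition \ref{outer}. As $\sigma(s_\infty)=0$ and $\theta$ is increasing, $\theta(s_\infty)=\pi$. The strict form of (\ref{trivial}) contradicts (\ref{upper}).

In the remaining case (\ref{turning}) holds, and (\ref{upper}) forces equality in Proposition \ref{area}. So the conclusions of Proposition \ref{outer} hold, and $Z(T-)=z_*$. As $s\downarrow0$ we have $\ell-au=k=X\cos\theta\to X>0$. Thus $L>0$ just below $T$, and $Q(T-)=z_*^2\geq Q(t_*)$. Since $\gamma=0$, (\ref{dQ}) shows that $Q$ is non-increasing on $(-\infty,T)$ and constant below $t_*$. Hence it is constant on $(-\infty,T)$. Then $K^2-F^2z^2$ is constant, so $K$ is non-increasing. Just below $T$ we have $\mu=0$, so $K$ is strictly decreasing there and hence positive. Therefore $K>0$ on $(-\infty,T)$, and (\ref{dQ}) gives $\mu=0$ on this interval.

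{\em (ii)} We have $\mathscr G\geq0$ on null sets and on centred balls. By {\em (i)} and Lemma \ref{classical}, $\mathscr G\geq0$ on every other minimiser too. So $\min\mathscr G=0$, and $T_0$ was arbitrary. \qed

\section{Proof of main results}

{\em Proof of Theorem \ref{main}.} Assume (S). Let $E$ be bounded with $V(E)=V(B(\tau))$. Choose $t_0\in(t_-,\tau)$ and let $P_0$, $V_0$ refer to the pair $(z_0,F_0)$ of Lemma \ref{reduction}. The new densities are at most the old ones on $(t_0,\tau)$, and equal to them above $\tau$. The set $E':=E\cup\{t\leq t_0\}$ therefore satisfies
\[
V_0(B(\tau)\setminus E')\leq V(B(\tau)\setminus E)=V(E\setminus B(\tau))=V_0(E'\setminus B(\tau)).
\]
That is, $V_0(E')\geq V_0(B(\tau))$. By Theorem \ref{key},
\[
P(B(\tau))=P_0(B(\tau))\leq P_0(E')\leq P(E)+|\Sm|A(t_0).
\]
Letting $t_0\downarrow t_-$ gives $P(E)\geq J(V(E))$.

Now let $R=+\infty$ and let $E$ be any set of finite volume. Put $\eta(r):=V(E\setminus B_r)$. For a.e.\ $r$ the section of $E$ on $\partial B_r$ has weighted area $|d\eta/dr|$, so $P(E\cap B_r)\leq P(E)+|d\eta/dr|$. The last term is integrable in $r$. The inequality for $E$ follows by letting $r\to\infty$ along a suitable sequence.

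Conversely, assume that centred balls are minimisers. Use the radial coordinate $v=\int_0^rA\,dr$ and write $j(v):=A$. The set $\{v<v_0+\eps\omega_1\}$ has the same volume as $\{v<v_0\}$. Its perimeter is
\[
\int_{\Sm}\sqrt{j^2+\eps^2|\nabla\omega_1|^2/\phi^2}\,d\omega,
\]
with $j$ and $\phi$ evaluated at $v_0+\eps\omega_1$. Let $\av{\cdot}$ denote the average over $\Sm$, so that $\av{\omega_1^2}=1/n$ and $\av{|\nabla\omega_1|^2}=m/n$. Then
\[
\av{j(v_0+\eps\omega_1)}-j(v_0)+\frac{m\eps^2}{2n\,(j\phi^2)(v_0)}\geq o(\eps^2)
\]
locally uniformly in $v_0$. Divide by $\eps^2$ and pass to the limit in distributions to get $d^2j/dv^2+m/(j\phi^2)\geq0$. As $dj/dv=H$ and $dv=j\,dr$, this is (S). \qed

{\em Proof of Theorem \ref{unique}.} A set satisfying {\em (i)--(iii)} has the same volume and perimeter as a centred ball, and so is a minimiser by Theorem \ref{main}.

Conversely, let $E$ be a minimiser with $V(E)=V(B(\tau))$. We first show that $E$ is essentially bounded if $R=+\infty$. With $\eta$ as above, Theorem \ref{main} gives
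\[
J(V(E)-\eta)+J(\eta)\leq P(E\cap B_r)+P(E\setminus B_r)=J(V(E))+2|d\eta/dr|
\]
for a.e.\ $r$. The function $J$ is Lipschitz near $V(E)$, and $J(\eta)\geq c_0\eta^{m/n}$ for small $\eta$ and some $c_0>0$ because the pole is regular. So $-d\eta/dr\geq(c_0/4)\eta^{m/n}$ for large $r$, and $\eta$ vanishes at a finite radius.

Apply Lemma \ref{reduction} with $t_0=-\infty$. As before, $P_0(E)\leq P(E)=P_0(B(\tau))$ and $V_0(E)\geq V_0(B(\tau))$. By Theorem \ref{key}, $E$ minimises the corresponding functional $\mathscr G$. Suppose that $E$ is not a centred ball. Then Lemma \ref{classical} applies to $(z_0,F)$ on $B(T)\supset E$. As the profile is strictly increasing there, $V_0(E)=V_0(B(\tau))$ and $E$ is a geodesic ball for the new metric.

Let $t_1\in[-\infty,\tau]$ be such that $z<z_0$ exactly for $t<t_1$. The two equalities of volume show that the new and old volumes of $B(\tau)\setminus E$ agree. So $E$ contains $B(t_1)$ up to a null set. The two metrics agree above $t_1$. Hence {\em (i)--(iii)} hold with the radii corresponding to $t_1$ and $T$. \qed

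{\em Proof of Corollaries \ref{spaceforms} and \ref{unweighted}.} Here primes denote $d/dr$. For $\phi=r$, $\sinh r$ or $\sin r$ we have $(\phi'/\phi)'=-1/\phi^2$, so (S) is the convexity of $h$. Conditions (A) and (B) hold because $\phi$ is increasing and $h'$ is non-negative and non-decreasing. The pole is regular as $h$ is Lipschitz near $0$. By Theorem \ref{unique}, a minimiser which is not a centred ball lies in $\{f=f(0)\}$. There the classical theorem identifies the minimisers as the geodesic balls.

If $f\equiv1$ then (S) reads $1-\phi'^2+\phi\phi''\geq0$. The derivative of $(1-\phi'^2)/\phi^2$ is $-2\phi'(1-\phi'^2+\phi\phi'')/\phi^3$, and Corollary \ref{unweighted} follows from Theorem \ref{main}. \qed

{\em Proof of Theorem \ref{sharp}.} Write $\psi$ as a function of $\xi:=|x|^2=e^{2t}$, and let primes denote $d/d\xi$. After a dilation we may assume that $\Delta\psi=2n\psi'+4\psi''<0$ at $\xi=1$. Choose a smooth cut-off $0\leq\chi\leq1$ supported in $(1/2,2)$ and equal to $1$ near $1$. For $0\leq\delta<1$ let $w$ be the solution of
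\[
2\xi w''=-(1-\delta)\chi\psi'
\]
which vanishes for $\xi\geq2$. It is affine in $\xi$ near $0$. Put
\[
F:=e^{\eps\psi},\qquad z:=e^{-t}(1-\eps w).
\]
The metric is $F^{-2}(1-\eps w)^{-2}|dx|^2$, which is smooth, and complete if $\psi$ is bounded. The density is $e^{m\eps\psi}$; we may rename $m\eps$ at the end. With $\Gamma:=1-\eps w+2\eps\xi w'$ we compute
\[
K=Fe^{-t}\Gamma,\qquad\mu=2\eps\xi Fe^{-t}\psi'\big(\Gamma-(1-\delta)\chi\big)\,dt .
\]
As $\Gamma\to1$ uniformly when $\eps\to0$, conditions (A) and (S) hold for fixed $\delta>0$ and small $\eps$. The inequality in (S) is strict wherever $\psi'>0$.

Let $U_d$ be the Euclidean unit ball centred at $de_1$. The perimeter and volume densities are $(1-\eps w)^{-m}$ and $(1-\eps w)^{-n}e^{-\eps\psi}$, and $J$ has slope $m+O(\eps)$ between $V(U_0)$ and $V(U_d)$. Therefore
\[
P(U_d)-J(V(U_d))=\eps m|\Sm|\big(\mathscr D(d)-\mathscr D(0)\big)+O(\eps^2),
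\]
where $\mathscr D(d)$ is the mean of $w$ over $\partial U_d$ minus the mean of $w-\psi/n$ over $U_d$. It suffices to show that $\mathscr D(d)<\mathscr D(0)$ for some $d$ when $\delta=0$, since this persists for small $\delta>0$.

Let $\delta=0$ and let $d>0$ be small. At the point $de_1+\omega$ of $\partial U_d$ we have $\xi=1+d^2+2d\omega_1$, and $\psi$ differs from $2w-2\xi w'$ by a constant. We use the identity $m\av{\omega_1g(\omega_1)}=\av{(1-\omega_1^2)\,dg/d\omega_1}$, first with $g=w$ and then with $g=(\omega_1+d)w'$:
\begin{align*}
\partial_d\mathscr D&=\av{2(d+\omega_1)w'-(nw-\psi)\omega_1}
=2d\,\big\langle w'\big\{(1-\omega_1^2)/m-\omega_1(\omega_1+d)\big\}\big\rangle\\
&=-\frac{4d^2}m\av{(1-\omega_1^2)(\omega_1+d)w''}
=\frac{2d^2}m\av{(1-\omega_1^2)(\omega_1+d)\psi'/\xi}.
\end{align*}
Since $\av{1-\omega_1^2}=m/n$ and $\av{\omega_1^2(1-\omega_1^2)}=m/(n(n+2))$, expansion about $\xi=1$ gives
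\[
\partial_d\mathscr D=\frac{2n\psi'(1)+4\psi''(1)}{n(n+2)}\,d^3+O(d^4).
\]
This is negative for small $d>0$, as required. Finally, $\psi=-e^{-\xi}$ is bounded, has $\psi'>0$, and satisfies $\Delta\psi<0$ for $\xi>n/2$. \qed

\end{document}
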